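\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cusp}{\mathbin{{\succ}{\prec}}}

\begin{document}

\title{Smoothly isotopic Lagrangian disk fillings of Legendrian knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Lagrangian disk in the standard symplectic 4-ball which is built from a Legendrian unlink by attaching disjoint bands is Hamiltonian isotopic to every Lagrangian disk that is smoothly isotopic to it relative to the boundary. It is enough that the two exteriors be diffeomorphic relative to the boundary.
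\end{abstract}

\maketitle

\section{Introduction}

A ribbon knot in $S^3$ can bound many ribbon disks in $B^4$, and telling them apart is a delicate problem of smooth topology. Suppose that the knot is Legendrian in $(S^3,\xi_{st})$ and that the disks are Lagrangian in $(B^4,\omega_{st})$. Then they can also be compared up to Hamiltonian isotopy, which is a priori a much finer relation.

For fillings of positive genus it is indeed much finer. Ekholm, Honda and K\'alm\'an \cite{EHK} found smoothly isotopic fillings that are not Hamiltonian isotopic, and Casals and Gao \cite{CG} found infinite families of them. The known results for disks look different. Eliashberg and Polterovich \cite{EP} proved that the standard unknot has only one Lagrangian disk filling; see also \cite{CDR}. Ekholm \cite{E} used augmentations to separate two disks bounded by a Legendrian $\overline{9_{46}}$, and Li and Tange \cite{LT} then showed that these disks are not even smoothly isotopic. They also constructed arbitrarily large families of smoothly distinct Lagrangian disks with a common boundary, and more such families appear in \cite{CP}. These results leave open whether two Lagrangian disks can be smoothly the same and symplectically different.

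In this paper, we show that this cannot happen if one of the disks has a Legendrian band presentation. Following Breen \cite{B}, call a Lagrangian disk \emph{strongly decomposable} if it is obtained from disks filling a standard Legendrian unlink by attaching Lagrangian saddles along disjoint Legendrian arcs. All the disks in \cite{E} and \cite{LT} are of this kind, and every ribbon disk becomes one after its bands are twisted sufficiently. The exterior $X_D$ of a Lagrangian disk $D$ is a symplectic filling of the contact $(+1)$-surgery on $\partial D$ \cite{CET}.

\begin{theorem}\label{thm1}
Let $D$ be a strongly decomposable Lagrangian disk filling of a Legendrian knot $\Lambda$, and let $D'$ be any Lagrangian disk filling of $\Lambda$. The following are equivalent.
\begin{enumerate}
\item $D$ and $D'$ are Hamiltonian isotopic.
\item $D$ and $D'$ are smoothly isotopic relative to the boundary.
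\item $X_D$ and $X_{D'}$ are diffeomorphic relative to the boundary.
\item The belt circle of each 2-handle of $X_D$ bounds a smoothly embedded disk in $X_{D'}$.
\end{enumerate}
\end{theorem}

The 2-handles in (4), one for each band, are constructed in Section \ref{sec:bands}. Nothing is assumed about how $D'$ is built. With no bands, the theorem is the uniqueness result of \cite{EP}. In (3) the boundary condition is needed, since the two disks for $\overline{9_{46}}$ have diffeomorphic exteriors \cite{LT}.

It follows that Hamiltonian invariants obstruct smooth isotopy.

\begin{corollary}\label{cor1}
Suppose that two Lagrangian disk fillings of $\Lambda$ are distinguished by some invariant of Hamiltonian isotopy, for example by their augmentations, and that one of them is strongly decomposable. Then they are not smoothly isotopic relative to the boundary.
\end{corollary}

Li and Tange observed that their theorem on $\overline{9_{46}}$ implies Ekholm's. By Corollary \ref{cor1} the two statements are equivalent, for a reason that has nothing to do with this particular knot. Theorem \ref{thm1} also shows that smooth symmetries are symplectic.

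\begin{corollary}\label{cor2}
Let $D$ be strongly decomposable, and let $\psi$ be a coorientation-preserving contactomorphism of $(S^3,\xi_{st})$ preserving $\partial D$. If $\psi$ extends to a diffeomorphism of the pair $(B^4,D)$, then its lift to the symplectization extends, from a neighborhood of infinity, to a symplectomorphism of $\C^2$ preserving the completed disk.
\end{corollary}

Behind these results is a rigidity property of Stein fillings. Menke \cite{M} proved that if a Legendrian knot has been stabilized with both signs, then every exact filling of its Legendrian surgery contains the corresponding 2-handle. After a single stabilization this is false. We show that for fillings with $b_2=0$ the only obstruction is then a smooth one.

\begin{theorem}\label{thm2}
Let $X$ be a Stein domain with $b_2(X)=0$, obtained from $\natural^m S^1\times B^3$ by attaching 2-handles along a Legendrian link each of whose components is a stabilization in the complement of the others. Then every exact filling of $\partial X$ that is diffeomorphic to $X$ relative to the boundary has completion symplectomorphic to that of $X$, by a map which is the identity outside a compact set.
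\end{theorem}

The proof starts from the idea, used in \cite{LT}, of attaching a $(-1)$-framed 2-handle so that a slice disk closes up to a sphere of square $-1$. We show that a band corresponds to a 2-handle attached along a stabilized knot. This leaves enough room to attach the $(-1)$-framed handle symplectically, in the manner of Gay \cite{Ga}, to all fillings at once. A theorem of Taubes then turns smooth disks into symplectic ones. Removing these disks, as in \cite{MT}, leaves a filling of a connected sum of copies of $S^1\times S^2$, which is unique.

We do not prove the theorem when neither disk is strongly decomposable; Remark \ref{limit} explains where the argument stops. We expect it to remain true.

\begin{conjecture}
Two Lagrangian disk fillings of a Legendrian knot in $(S^3,\xi_{st})$ that are smoothly isotopic relative to the boundary are Hamiltonian isotopic.
\end{conjecture}

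\section{Preliminaries}

\subsection{}\label{disks}
A \emph{Lagrangian disk filling} of $\Lambda$ is a properly embedded Lagrangian disk in $B^4$ that is conical near its boundary $\Lambda$. We complete it by the cone over $\Lambda$ to a plane in $\C^2$. Two fillings are \emph{Hamiltonian isotopic} if their completions are related by a compactly supported Hamiltonian isotopy. After rescaling, such an isotopy gives a smooth isotopy relative to the boundary. By Gromov \cite{Gr}, every compactly supported symplectomorphism of $\C^2$ is the time-one map of a compactly supported Hamiltonian isotopy.

\subsection{}\label{band}
Let $e$ be an embedded Legendrian arc that meets a Legendrian link $L$ only at its endpoints and is not tangent to $L$ there. Near $e$ there are coordinates with contact form $dz-y\,dx$ in which the two strands of $L$ have fronts $z=0$ and $z=x$, and
\[
e=\{x=z=0,\ 0\le y\le 1\}.
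\]
By extending $e$ slightly, we can make the $y$-range of this chart as large as we wish, at the cost of shrinking it in $x$ and $z$. Since $(x,y,z)\mapsto(sx,y,sz)$ is a contactomorphism, any fixed compactly supported construction with fronts can be carried out in the chart.

\emph{Surgery along $e$} replaces the crossing of the two fronts by two consecutive crossings. In the Lagrangian projection, the parallel lines $y=0$ and $y=1$ are replaced by two arcs with one positive crossing. This crossing is a contractible Reeb chord, and resolving it is the pinch move. So there is a Lagrangian saddle cobordism from $L$ to the new link \cite{EHK,DR}. Smoothly, it is the band along $e$ that adds a half twist to the two strands.

A Lagrangian disk is \emph{strongly decomposable} if, up to Hamiltonian isotopy, it is obtained as follows. Take a standard Legendrian unlink $U=U_0\cup\dots\cup U_r$ with its disjoint Lagrangian disks, and attach saddles along disjoint Legendrian arcs $e_1,\dots,e_r$. The arcs join the components of $U$ in a tree. We number them so that $e_k$ joins $U_k$ to $U_0\cup\dots\cup U_{k-1}$.

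\subsection{}\label{exterior}
The completion $\widehat X$ of a Liouville filling $X$ of $(Y,\xi)$ contains the symplectization of $(Y,\xi)$. Two Liouville fillings are \emph{equivalent} if there is a symplectomorphism of their completions which is the identity of the symplectization outside a compact set. Suppose that they induce the same contact form on $Y$. Conjugating by the Liouville flows, we then obtain a symplectomorphism of the fillings themselves which is the identity near the boundary.

We write $Y(L)$ for the result of contact $(+1)$-surgery on every component of a Legendrian link $L\subset S^3$. If $\cO\subset S^3$ is an open set whose boundary misses $L$, then $\cO(L)$ denotes the corresponding part of $Y(L)$. For the standard unlink, $Y(U)=(\sharp^{r+1}S^1\times S^2,\xi_{st})$.

\begin{theorem}[{\cite[Theorem 1.1 and its proof]{CET}}]
If $D$ is a Lagrangian disk filling of $\Lambda$, then the complement $X_D$ of a suitable thin neighborhood of $D$ is a strong symplectic filling of $Y(\Lambda)$.
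\end{theorem}

The manifold $X_D$ has the homology of a circle, and $H^1(X_D)\to H^1(Y(\Lambda))$ is an isomorphism. So the Liouville form near the boundary extends over $X_D$.

Given two fillings $D$ and $D'$, the Lagrangian neighborhood theorem identifies a neighborhood of $D\cup\overline{\C^2\setminus B^4}$ with the corresponding neighborhood for $D'$, by a map which is the identity outside $B^4$. We cut out both exteriors by the same hypersurface in this neighborhood. In this way $\partial X_D=\partial X_{D'}$.

\begin{lemma}\label{toham}
If $X_D$ and $X_{D'}$ are equivalent, then $D$ and $D'$ are Hamiltonian isotopic.
\end{lemma}

\begin{proof}
A symplectomorphism $X_D\to X_{D'}$ that is the identity near the boundary extends over the common neighborhood. The result is a compactly supported symplectomorphism of $\C^2$ taking $D$ to $D'$. Now apply Gromov's theorem.
\end{proof}

\subsection{}
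We use contact handle slides \cite{DG2,Av,CM} in the following form. Let $s$ and $\ell$ be Legendrian knots meeting at a single point, where their fronts have a quadratic tangency. Choose a contact form near $s\cup\ell$ that equals $dz-y\,dx$ near this point, and write $k^t$ for the image of a curve $k$ under the time-$t$ Reeb flow. We say that $k^t$ is at \emph{level} $t$.

There are two ways to smooth the tangency. The \emph{crossing sum} $s\times\ell$ exchanges the two branches, so that the fronts cross. The \emph{cusp sum} $s\cusp\ell$ joins the two left branches by one cusp and the two right branches by another.

\begin{lemma}\label{slide}
Perform contact $(+1)$-surgery on $\ell$, and let $t,t'>0$ be small. In the resulting manifold, $s^t$ is Legendrian isotopic to
\begin{itemize}
\item $(s\times\ell)^{-t'}$, if the front of $s$ touches that of $\ell$ from above;
\item $(s\cusp\ell)^{-t'}$, if it touches from below.
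\end{itemize}
The isotopy stays near $s\cup\ell$ and between the levels $-t'$ and $t$. Smoothly it is a handle slide along a band at the point of tangency.
\end{lemma}

To check the conventions, recall that the surgery cuts along a ribbon of $s\cup\ell$ and reglues by a Dehn twist along $\ell$. The two sums are the images of $s$ under this twist and its inverse, and homology decides which one occurs. Orient both fronts to the right. Let $\mu$ be the meridian of $\ell$ and $\ell'$ its Legendrian push-off, so that the surgery kills $\ell'+\mu$. In the complement of $\ell$, the first curve in the lemma represents $s^t+(\ell'+\mu)$ and the second represents $s^t-(\ell'+\mu)$, as they should.

We also use the cancellation lemma \cite{DG1}: contact $(+1)$-surgery on a knot and contact $(-1)$-surgery on its push-off cancel, within a solid torus containing both.

\subsection{}
The following theorem is our only input from gauge theory.

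\begin{theorem}[Taubes \cite{T}, Li \cite{Li}]\label{taubes}
Let $M$ be a closed symplectic 4-manifold with $b^+(M)>1$. Every smoothly embedded sphere of square $-1$ in $M$ is homologous, up to sign, to a symplectically embedded sphere.
\end{theorem}

The class of a symplectic sphere of square $-1$ has $c_1=1$ and nonzero Gromov--Witten invariant. It is therefore represented by a stable $J$-holomorphic curve of genus zero for every tame $J$ \cite{Mc}. We also recall that every closed contact 3-manifold has a concave symplectic cap with $b^+>1$ \cite{EH2}.

\subsection{}
Finally, we need the well-known uniqueness of fillings of $\sharp^mS^1\times S^2$, in its form relative to the boundary.

\begin{proposition}\label{base}
Let $X_1$ and $X_2$ be strong fillings of $(\sharp^mS^1\times S^2,\xi_{st})$ with exact symplectic forms, inducing the same contact form on the boundary. Then there is a symplectomorphism $X_1\to X_2$ which is the identity near the boundary.
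\end{proposition}

\begin{proof}
The contact structure is supported by an open book $\pi$ with planar page $P$ and trivial monodromy. By Wendl \cite[Theorem 1]{W}, each $X_i$, enlarged by a piece of its cylindrical end, carries an allowable symplectic Lefschetz fibration over the disk with boundary $\pi$. It has no singular fibers, because a nonempty product of positive Dehn twists along essential curves is nontrivial. The components of $\mathrm{Diff}(P,\partial P)$ are contractible, so the identity of the boundary extends to an isomorphism of the two bundles.

The symplectic structures with convex boundary supported by this bundle form a contractible space, as do the contact structures supported by $\pi$ \cite{LVW}. Hence the two forms are joined by a path of strong fillings of the fixed contact manifold. The underlying manifold is $\natural^mS^1\times B^3$, so $H^2$ vanishes and $H^1$ surjects onto $H^1$ of the boundary. Thus the path is a Liouville homotopy. Moser's argument gives an equivalence, and Subsection \ref{exterior} gives the required map.
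\end{proof}

\section{Symplectic disks from smooth disks}\label{sec:disks}

Let $N(\sigma)$ be the solid torus $S^1\times\{\rho^2\le\sigma\}$ with contact form $\alpha=d\varphi+\rho^2d\theta$. Here $(\rho,\theta)$ are polar coordinates and both angles have period $2\pi$. We frame its core by the curves $\theta=\mathrm{const}$. On the symplectization we write the Liouville form as $\lambda=p\alpha$ with $p>0$, and we set $q=p\rho^2$. Then
\[
\lambda=p\,d\varphi+q\,d\theta,\qquad 0\le q\le\sigma p .
\]

Every framed transverse knot has a neighborhood $N(\sigma_0)$ with $\sigma_0$ small. By \emph{$0$-surgery} on the knot we mean replacing this neighborhood by $T^2\times[-\pi/2,\arctan\sigma_0]$ with the form $\cos\tau\,d\varphi+\sin\tau\,d\theta$, where the $\varphi$-circles are collapsed at $\tau=-\pi/2$. This is an inadmissible transverse surgery in the sense of \cite{Co}.

\begin{definition}
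A framed transverse link $O=O_1\cup\dots\cup O_r$ in a closed contact 3-manifold $(Y,\xi)$ is a \emph{thick system} if the following hold.
\begin{itemize}
\item[(T1)] The components are rationally null-homologous, and all their rational linking numbers and framings are zero.
\item[(T2)] Each $O_k$ has a neighborhood $N_k=N(\sigma_k)$ with $\sigma_k>1$ which is disjoint from $O_{k+1},\dots,O_r$.
\item[(T3)] The result of $0$-surgery on $O$ is $(\sharp^mS^1\times S^2,\xi_{st})$ for some $m$.
\end{itemize}
\end{definition}

If $Y=\partial X$ and $b_2(X)=0$, then $H_1(Y;\Q)\to H_1(X;\Q)$ is injective, and linking numbers in $Y$ equal intersection numbers of surfaces in $X$. So (T1) holds if $O$ bounds disjoint disks in $X$ that induce its framings. Conversely, (T1) implies that any disks in $X$ bounded by the $O_k$ induce the given framings and have pairwise intersection number zero.

\begin{proposition}\label{exist}
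Let $O\subset Y$ be a thick system, and let $X$ be a Liouville filling of $Y$ with $b_2(X)=0$. Suppose that each $O_k$ bounds a smoothly embedded disk in $X$. Then $\widehat X$ contains disjoint properly embedded symplectic planes $\Delta_1,\dots,\Delta_r$ which agree with the cones over $O_1,\dots,O_r$ outside a compact set.
\end{proposition}

\begin{proof}
We use descending induction on $k$. Suppose that $\Delta_l$ has been found for all $l>k$. Choose a contact form $\alpha$ on $Y$ that is standard on $N_k$, and identify $X$ with the domain in $\widehat X$ bounded by $\{p=1\}$. Let $\delta\subset X$ be a smooth disk bounded by $O_k$.

\smallskip
\emph{Step 1: a symplectic cut.} Choose $c>1$ so large that the $\Delta_l$ are conical in $\{p\ge c-1\}$. In the cone over $N_k$ consider the set
\[
A=\{p-q\ge c\}.
\]
On $A$ we have $q<p$. Since $\sigma_k>1$, the set $A$ stays away from the boundary of the cone and is closed in $\widehat X$. By (T2) it misses the $\Delta_l$.

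The function $p-q$ generates the free circle action $\partial_\varphi-\partial_\theta$. Let $Z$ be the symplectic cut \cite{Le} obtained by removing the interior of $A$ and collapsing the orbits in $\partial A$. Then $\partial A$ becomes a symplectic plane $C$, and $Z\setminus C=\widehat X\setminus A$. Smoothly, $Z$ is the interior of the union of $X$ and a 2-handle attached along $O_k$ with framing $-1$, and $C$ is the cocore.

Thus $S=\delta\cup\{q=0,\ 1\le p\le c\}$ is a smoothly embedded sphere in $Z$ which spans $H_2(Z;\Q)$. By (T1) and Stokes' theorem,
\begin{equation}\label{numbers}
S\cdot S=-1,\qquad S\cdot C=1,\qquad S\cdot\Delta_l=0,\qquad \omega(S)=2\pi c .
\end{equation}

\smallskip
\emph{Step 2: $Z$ is convex at infinity.} By (T1) there is a closed 1-form $\eta$ on $Y\setminus O_k$ that equals $d\theta$ on $N_k$ and vanishes near $O_l$ for $l>k$. Consider the primitive $\lambda+c\eta$ of $\omega$ on the part of $Z$ where $p>c$. In the cone over $N_k$, put $u=c-p+q$, so that $C=\{u=0\}$. There
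\[
\lambda+c\eta=(q+c)\,d(\varphi+\theta)-u\,d\varphi .
\]
This form is smooth along $C$, and its Liouville field $V$ is tangent to $C$. The field is also tangent to the cones over the $O_l$. We have $dp(V)=p$ over $N_k$, and $dp(V)-p$ is bounded elsewhere. So the end of $Z$ is the positive end of the symplectization of a closed contact manifold, and $C$ and the $\Delta_l$ are conical in it.

\smallskip
\emph{Step 3: an exceptional sphere in $Z$.} Fix a concave cap $(W,\omega_W)$ of this contact manifold with $b^+(W)>1$. For large $R$, glue $(W,R\omega_W)$ to a compact domain $Z_R\subset Z$, and call the closed symplectic manifold $M_R$. By Theorem \ref{taubes} and \eqref{numbers}, the class of $S$ is represented by a symplectic sphere in $M_R$. The sign is positive because $\omega(S)>0$.

Let $W^+$ be the union of $W$ and a collar of $\partial Z_R$ of fixed Liouville length. Up to scale, $W^+$ and the parts of $C$ and $\Delta_l$ in it do not depend on $R$. Fix a compatible almost complex structure on $W^+$ making these parts holomorphic. By monotonicity, there is $a_0>0$ such that every nonconstant closed holomorphic curve meeting $W$ has area at least $Ra_0$. Take $R>2\pi c/a_0$. Extend the almost complex structure to a tame $J$ on $M_R$ that makes $C\cap Z_R$ and the $\Delta_l\cap Z_R$ holomorphic and is otherwise generic.

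There is a stable $J$-curve of genus zero in the class of $S$. Its area is $2\pi c$, so it misses $W$. No component lies in the exact collar, in $C$, or in a plane $\Delta_l$. Hence every component passes through the region where $J$ is generic, and the simple curve underlying it has $c_1\ge1$. Since $c_1(S)=1$, the stable curve is a single simple sphere $E\subset Z_R$. It is embedded by the adjunction formula.

As $S$ spans $H_2(Z;\Q)$ and $E\cdot S=-1$, the spheres $E$ and $S$ are rationally homologous in $Z$. By \eqref{numbers} and positivity of intersections, $E$ misses the $\Delta_l$ and meets $C$ once, transversely and positively.

\smallskip
\emph{Step 4: undoing the cut.} Near $C$, the functions $q$ and $u$ are the moment maps of a product $C\times\C$. A Hamiltonian isotopy supported near $C$ and preserving $C$ moves the point $E\cap C$ to $q=u=0$. By a further local isotopy through symplectic surfaces, we make $E$ orthogonal to $C$ \cite[Lemma 2.3]{Go} and then equal to $\{q=0\}$ near this point. Now
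\[
\Delta_k=(E\setminus C)\cup\{q=0,\ p\ge c\}\subset(\widehat X\setminus A)\cup A
\]
is a properly embedded symplectic plane. It misses the $\Delta_l$ and agrees with the cone over $O_k$ outside a compact set.
\end{proof}

\begin{proposition}\label{unique}
Let $O\subset Y$ be a thick system. Let $X_1$ and $X_2$ be Liouville fillings of $Y$ with $b_2=0$, in both of which each $O_k$ bounds a smoothly embedded disk. Then $X_1$ and $X_2$ are equivalent.
\end{proposition}

\begin{proof}
Choose disjoint small neighborhoods $N(\sigma_0)$ of the $O_k$ and a contact form $\alpha$ that is standard on them. Proposition \ref{exist} gives planes $\Delta_k^i\subset\widehat X_i$, all conical in $\{p\ge P_0\}$ for some $P_0$. By Stokes' theorem, the disk cut off from $\Delta_k^i$ by $\{p=P_0\}$ has area $2\pi P_0$. By (T1), it induces the given framing of $O_k$.

The symplectic neighborhood theorem therefore extends the coordinates $(p,\varphi,q,\theta)$ from the end to a tube
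\[
T_k=\{p\ge0,\ 0\le q<\epsilon\}
\]
around $\Delta_k^i=\{q=0\}$, where $(p,\varphi)$ and $(q,\theta)$ are symplectic polar coordinates. After increasing $P_0$ and decreasing $\epsilon$, we find the same model
\[
\cU=\{p>P_0\}\cup T_1\cup\dots\cup T_r
\]
in both $\widehat X_1$ and $\widehat X_2$.

By (T1), there is a closed 1-form $\eta$ on $Y\setminus O$ that equals $d\theta$ on each $N(\sigma_0)$. On the complement of the planes in $\cU$, the form $\lambda-\epsilon\eta$ is a primitive of $\omega$. On $T_k$ it is given by
\[
p\,d\varphi+(q-\epsilon)\,d\theta .
\]
For large $P$, define a closed hypersurface $\Sigma\subset\cU$ as follows. Outside the tubes it is $\{p=P\}$. In each tube it is obtained by rounding the corner of
\[
\{p=P,\ q\ge\epsilon/2\}\cup\{q=\epsilon/2,\ p\le P\}.
\]
It bounds a compact domain $X_i'\subset\widehat X_i$ that misses the planes. The Liouville field of $\lambda-\epsilon\eta$ points out of $X_i'$. In a tube this holds because the field is $p\,\partial_p+(q-\epsilon)\partial_q$, and elsewhere it holds because $P$ is large.

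We identify the contact structure on $\Sigma$. Outside the tubes its contact form is $P\alpha-\epsilon\eta$. For large $P$, we can cut off $\eta$ through contact forms so that it is supported in the solid tori $N(\sigma_0)$. The structure is then $\xi$ outside these solid tori. Inside each of them it is invariant under the torus action, and the coefficients of $d\varphi$ and $d\theta$ turn monotonically, through an angle less than $\pi$, from the direction $(0,-1)$ to the direction $(1,\sigma_0)$. So $\Sigma$ is the $0$-surgery on $O$.

By (T3) and Proposition \ref{base}, there is a symplectomorphism $X_1'\to X_2'$ which is the identity near $\Sigma$. Extending it by the identity of $\cU$ gives an equivalence.
\end{proof}

\section{Stabilized 2-handles}

We say that a Legendrian knot $K$ is a \emph{stabilization in} an open set $\cW$ if there is a Legendrian knot with a standard neighborhood $N'\subset\cW$ such that $K$ is its stabilization inside $N'$. This property is invariant under Legendrian isotopy in $\cW$.

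\begin{lemma}\label{thick}
Let $K$ be a stabilization in $\cW$. Perform Legendrian surgery on $K$ inside an arbitrarily small standard neighborhood $\nu$, and let $\nu_K$ be the new solid torus. Then $\nu_K$ has a transverse core $O$, framed as the belt circle of the 2-handle, with the following properties.
\begin{enumerate}
\item In the surgered $\cW$, the knot $O$ has a neighborhood $N(\sigma)$ with $\sigma>1$.
\item The $0$-surgery on $O$ turns $\nu_K$ back into $\nu$, relative to the boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu$ be the meridian of $K$ and $\kappa$ its contact longitude. The dividing curves of $\partial\nu$ and $\partial N'$ have classes $\kappa$ and $\kappa+\mu$, and $N'\setminus\nu$ is a basic slice \cite{EH1}. The meridian of $\nu_K$ is $m=\kappa-\mu$. The framing of the belt circle is $l=-\mu$, with the sign chosen so that $(m,l)$ has the same orientation as $(\mu,\kappa)$. Up to sign, the two dividing classes are therefore $l-m$ and $2l-m$.

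The characteristic foliation of $\partial N(\sigma)$ is directed by $\sigma\partial_\varphi-\partial_\theta$. Perturb $\partial N(1)$ and $\partial N(2)$ to convex tori with two dividing curves each. Their dividing classes are again $l-m$ and $2l-m$, and the region between them is a basic slice.

A solid torus with two longitudinal dividing curves has a unique tight structure, and a basic slice is determined by its slopes and its sign \cite{H}. The map $(\varphi,\theta)\mapsto(-\varphi,-\theta)$ preserves the plane field of the model and reverses its coorientation. So, whatever the sign, the pair consisting of the surgered $N'$ and $\nu_K$ is contactomorphic to the perturbed pair $(N(2),N(1))$. Let $O$ be the core. This proves (1).

The $0$-surgery turns $N(1)$ into the solid torus with $\tau\in[-\pi/2,\pi/4]$. It is a standard neighborhood of a transverse knot, and hence tight. Its meridian is $l=-\mu$, and its perturbed boundary has two dividing curves of class $\kappa$. By uniqueness, it is $\nu$.
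\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Apply Lemma \ref{thick} to each attaching circle, taking for $\cW$ the complement of the others, and choose the surgery tori small. The resulting link $O\subset\partial X$ satisfies (T2) and (T3). It bounds the cocores, so it satisfies (T1). Its components also bound smooth disks in any filling that is diffeomorphic to $X$ relative to the boundary. The theorem follows from Proposition \ref{unique}.
\end{proof}

\section{Handle decompositions of Lagrangian disk exteriors}\label{sec:bands}

A band of a ribbon disk contributes a 2-handle to the exterior \cite[Section 6.2]{GS}. Legendrian surgery descriptions of Lagrangian saddles were given in \cite{CET}. We need one in which the attaching circle is visibly a stabilization.

\begin{lemma}\label{bandlemma}
Let $e$ be a Legendrian arc joining two different components $a$ and $b$ of a Legendrian link $L$, and let $L_+$ be the result of surgery along $e$. Let $\cW$ be a small neighborhood of $b\cup e$, and let $\cO$ be an open set containing $\cW\cup a$ whose closure misses the other components of $L$. There is a Legendrian knot $K\subset\cW\setminus L$, depending only on $\cW$ and the part of $L\cup e$ inside it, with the following properties.
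\begin{enumerate}
\item There is a contactomorphism $\Phi$ from the Legendrian surgery on $K\subset Y(L)$ to $Y(L_+)$ which is the identity outside $\cO$.
\item $K$ is a stabilization in $\cO(L)$.
\item Suppose that all components of $L$ have $tb=-1$ and bound a union $F$ of disjoint smooth disks in $B^4$. Let $F_+$ be obtained from $F$ by attaching the band. Then $\Phi$ extends to a diffeomorphism from the exterior of $F$, with a 2-handle attached along $K$, to the exterior of $F_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the chart of Subsection \ref{band}, in which $a$ has front $z=0$ and $b$ has front $z=x$. Choose $x_0<0$ and a function $f$ such that
\begin{itemize}
\item $f(x)=x$ outside a compact subinterval of $\{x<0\}$;
\item $f<0$ on $\{x<0\}$, except for a nondegenerate maximum $f(x_0)=0$.
\end{itemize}
Let $b_0$ be obtained from $b$ by changing its front to $z=f(x)$. Then $b_0$ meets $a$ at one point, over $x_0$, where its front touches that of $a$ from below. The crossing sum $a\times b_0$ has two consecutive crossings, at $x_0$ and at $0$. So replacing $a\cup b$ by $a\times b_0$ gives $L_+$.

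For small $t>0$, the knot $b_0^{-t}$ is Legendrian isotopic to $b$ in $\cW\setminus a$. We identify the two by an ambient contact isotopy, and we set $K=b_0^{t}$. The surgery diagram now has three levels:
\[
b_0^{-t}\ \text{with coefficient }+1,\qquad a\ \text{with coefficient }+1,\qquad K=b_0^{t}.
\]
Decreasing $t$ changes this diagram by an isotopy in $\cW\setminus a$. So we may assume that $t$ is small enough for Lemma \ref{slide}.

(1) Slide $a$ down across $b_0^{-t}$. Since the front of $a$ touches that of $b_0$ from above, $a$ becomes $(a\times b_0)^{-2t}$. The slide does not disturb $K$. Afterwards nothing lies between $b_0^{-t}$ and its push-off $K$, so the $(+1)$-surgery on the first cancels the $(-1)$-surgery on the second. What remains is contact $(+1)$-surgery on $(a\times b_0)^{-2t}$. Translating this knot back to level $0$ gives $\Phi$.

(2) This time, slide $K$ down across $a$. Since the front of $b_0$ touches that of $a$ from below, $K$ becomes $K^\flat=(b_0\cusp a)^{-t/2}$. The front of $K^\flat$ has a cusp near $x_0$ whose two branches, $z=-t/2$ and $z=f(x)-t/2$, cross at $x=0$. They enclose a disk
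\[
Q=\{x_0\le x\le0,\ f(x)-t/2\le z\le-t/2\},
\]
up to the rounding of the cusp. The front $z=0$ of $a$ lies above $Q$, and the front $z=f(x)-t$ of $b_0^{-t}$ lies below $Q$. No other strand meets $Q$.

We can therefore shrink $Q$ into a small neighborhood of the crossing that contains no other part of the diagram. A cusp followed by a crossing of its own two branches is a stabilization of a plain cusp. Thus $K^\flat$, and hence $K$, is a stabilization in $\cO(L)$.

(3) All the surgeries on $L$ are smooth $0$-surgeries. Let $F_a$ and $F_b$ be the disks bounded by $a$ and $b$. The slide in (1) is an isotopy of $a$ in the boundary of the exterior of the other disks. It extends to an ambient isotopy of that exterior, which replaces $F_a$ by its band sum with a parallel copy of $F_b$. After the slide, attaching the 2-handle along $K$ undoes the surgery on $b$, and so it fills in $F_b$.

Hence we obtain the exterior of the band sum of $F_a$ and $F_b$ along the band that creates the crossing at $x_0$. Moving this band along the two strands to $x=0$ turns it into the band along $e$.
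\end{proof}

\begin{proposition}\label{system}
Let $D$ be a strongly decomposable filling of $\Lambda$ with $r$ bands. Then $X_D$ is obtained from the exterior of the disks filling the unlink by attaching $r$ smooth 2-handles whose belt circles are represented by a thick system in $Y(\Lambda)$.
\end{proposition}

\begin{proof}
With the notation of Subsection \ref{band}, put
\[
G_k=U_0\cup\dots\cup U_k\cup e_1\cup\dots\cup e_k .
\]
Let $L_k$ be obtained from $U$ by surgery along $e_1,\dots,e_k$, and let $D_k$ be the corresponding union of disks. Making the bands thinner changes $(L_k,D_k)$ only by an ambient isotopy that is contact on the boundary. We prove the following by induction on $k$.

\smallskip
\emph{For every small neighborhood $\cO$ of $G_k$, the bands can be chosen in $\cO$ so that $Y(L_k)$ contains a thick system $O_1,\dots,O_k$ with $N_1,\dots,N_k\subset\cO(L_k)$. The $O_j$ are belt circles of 2-handles of the exterior of $D_k$, and they bound disjoint disks there that induce their framings.}

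\smallskip
For $k=0$ the system is empty, and (T3) holds because $L_0=U$.

For the inductive step, take $b=U_k$ and $e=e_k$. Choose a neighborhood $\cW\subset\cO$ of $b\cup e$ that meets $G_{k-1}$ only in a short arc of $U$ through the endpoint of $e$. Let $K$ be the knot of Lemma \ref{bandlemma} for $U\cup e$ and $\cW$. It is disjoint from $G_{k-1}$, because the arcs $e_j$ are disjoint from $e$. Choose a standard neighborhood $\nu$ of $K$ and a neighborhood $\cO'\subset\cO$ of $G_{k-1}$ whose closure misses $\nu$ and $b$.

Apply the inductive hypothesis to $\cO'$, with bands that miss $\cW$. Then $L_{k-1}$ agrees with $U$ in $\cW$, so Lemma \ref{bandlemma} applies to $L_{k-1}$ with the same knot $K$. The solid tori $N_1,\dots,N_{k-1}$ lie in $\cO'(L_{k-1})$, so they miss $\nu$ and survive the surgery on $K$.

By Lemma \ref{bandlemma}(2) and Lemma \ref{thick}, after shrinking $\nu$ if necessary, there is a transverse knot $O_k\subset\nu_K$ with a neighborhood $N_k=N(\sigma_k)$, $\sigma_k>1$, in the surgered $\cO$. We use $\Phi$ to carry all these knots and solid tori into $\cO(L_k)$, and we check the three conditions.

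Since $O_k\subset\nu_K$, it misses $N_1,\dots,N_{k-1}$. This gives (T2). By Lemma \ref{thick}(2), the $0$-surgery on $O_k$ returns $Y(L_{k-1})$ with $O_1,\dots,O_{k-1}$ in their original positions. This gives (T3). By Lemma \ref{bandlemma}(3), the exterior of $D_k$ is the exterior of $D_{k-1}$ with one more 2-handle. The knot $O_k$ bounds its cocore, which is disjoint from the disks bounded by $O_1,\dots,O_{k-1}$. The exterior has $b_2=0$, so (T1) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
That (1) implies (2) was noted in Subsection \ref{disks}.

If (2) holds, then there is a diffeomorphism $(B^4,D)\to(B^4,D')$ which is the identity on $S^3$. We can isotope it to agree with the chosen identification of the neighborhoods of $D$ and $D'$. This uses the uniqueness of tubular neighborhoods, the connectedness of $\mathrm{Diff}(D^2,\partial D^2)$, and $\pi_2(SO(2))=0$. So (3) holds.

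Condition (3) implies (4), because the belt circles bound the cocores in $X_D$.

Finally, assume (4). By Propositions \ref{system} and \ref{unique}, the fillings $X_D$ and $X_{D'}$ are equivalent. Then (1) follows from Lemma \ref{toham}.
\end{proof}

Corollary \ref{cor1} is the implication from (2) to (1).

\begin{proof}[Proof of Corollary \ref{cor2}]
By \cite{El}, $\psi$ is contact isotopic to the identity. So its lift extends from a neighborhood of infinity to a symplectomorphism $\Psi$ of $\C^2$. Up to rescaling, the image of the completed disk under $\Psi$ is the completion of a filling $D'$ of $\partial D$.

Composing $\Psi$ with the inverse of the given smooth extension yields a diffeomorphism $(B^4,D)\to(B^4,D')$ which is the identity on $S^3$. As in the preceding proof, condition (3) holds. So a compactly supported Hamiltonian diffeomorphism takes the completion of $D'$ to that of $D$. Its composition with $\Psi$ is the required map.
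\end{proof}

\section{Relationship with the examples of Li and Tange}

\begin{remark}
Let $W_1$ and $W_2$ be the exteriors of the two disks for $\overline{9_{46}}$. In \cite{LT}, a $(-1)$-framed 2-handle $h$ is attached along the belt circle of the 2-handle of $W_1$. The disks are separated by finding a sphere of square $-1$ in $W_1\cup h$ and a Stein diagram for $W_2\cup h$. The cut in Proposition \ref{exist} is a symplectic version of $h$, and it needs no diagram of the second disk. For every Lagrangian disk $D'$ with this boundary, Theorem \ref{thm1} says that the attaching circle of $h$ is slice in $X_{D'}$ exactly when $D'$ is Hamiltonian isotopic to the first disk.

By Lemma \ref{bandlemma}, the common boundary of $W_1$ and $W_2$ is the Legendrian surgery on a stabilized knot in $\sharp^2S^1\times S^2$. So this example also shows that the smooth hypothesis in Theorem \ref{thm2} cannot be dropped.
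\end{remark}

\begin{remark}\label{limit}
The disjointness of the arcs is used in Proposition \ref{system}, to keep each attaching circle $K$ away from the solid tori $N_j$ of the earlier bands. In a general decomposable disk, a later arc may run between the two strands of an earlier band, through the region over the disk $Q$. It can then obstruct the destabilization, and our argument does not give (T2). Breen \cite{B} has proposed knots that may be decomposably but not strongly decomposably slice.

Every Lagrangian disk exterior has a Weinstein handle decomposition, by Breen, Roy and Wang \cite{BRW}. The belt circle of an arbitrary Weinstein handle, however, is only known to have neighborhoods $N(\sigma)$ with $\sigma<1$. This is just short of what Step 1 of Proposition \ref{exist} requires.
\end{remark}

\end{document}
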